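\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\SA}{\mathscr{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Re}{\mathrm{Re}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Whittaker-Plancherel inversion for quasi-split groups]{A Whittaker-Plancherel Inversion Formula and the Regularity of Bessel Distributions for Quasi-split Groups}
\author{Claude}
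\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split reductive group over a local field of characteristic zero. We prove that the Bessel distribution of every irreducible generic representation of $G$ is a locally integrable function, in fact locally $L^p$ for an explicit $p>1$. The Whittaker-Fourier coefficient of a test function, and each of its Kloosterman orbital integrals, is then expanded in terms of absolutely convergent integrals against Bessel functions. This extends the inversion formula of Qi and Yang from $\SL_2(\mathbb C)$ to all such groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a local field of characteristic zero. Let $G$ be the group of $F$-points of a quasi-split connected reductive group which is not a torus. Fix a Borel subgroup $B=TN$, with modulus character $\delta$, and a representative $w$ of the longest Weyl element. We normalize Haar measures so that $dg=\delta(t)^{-1}du\,dt\,dv$ for $g=utwv$ in the open cell $\Omega=NTwN$. Write the sum of the positive absolute roots as $\sum a_\alpha\alpha$, with $\alpha$ simple, and put
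\[ M=\max_\alpha a_\alpha . \]
For example, $M=\lfloor n^2/4\rfloor$ for $\GL_n$.

Let $\psi$ be a generic unitary character of $N$. The \emph{Whittaker-Fourier coefficient} of $f\in C_c^\infty(G)$ is
\[ W_\psi(f)=\int_N f(u)\psi(u)\,du . \]

Let $G\times G$ act on $G$ by $(x,y)\cdot g=xgy^{-1}$. Put $U=N\times N$ and $\chi(u,v)=\overline{\psi(u)}\psi(v)$. An element $g$ is \emph{relevant} if $\chi$ is trivial on its stabilizer $U_g$. For such $g$ and $h\in C_c^\infty(G)$, define the orbital integral
\[ O_h(g)=\int_{U/U_g}h(n\cdot g)\chi(n)\,dn . \]
The identity and the elements of $\Omega$ are relevant, and for these we take
\[ O_h(1)=\int_N h(u)\overline{\psi(u)}\,du,\qquad O_h(g)=\iint_{N\times N}h(ugv)\overline{\psi(u)\psi(v)}\,du\,dv\quad(g\in\Omega). \]

We come to the Bessel functions. Let $\pi$ be an irreducible smooth admissible representation of $G$, of Casselman-Wallach type if $F$ is Archimedean. Let $h(g)=\langle\pi(g)v,v^\vee\rangle$ be a matrix coefficient. Its orbital integrals usually diverge, so we set
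\begin{equation}\label{eq:trunc}
O_h(g)=\lim_{R\to\infty}O_{h\vartheta_R}(g),\qquad \vartheta_R(x)=\vartheta(\|x\|/R),
\end{equation}
where $\|\cdot\|$ is a norm on $G$ and $\vartheta\in C_c^\infty(\mathbb R)$ equals $1$ near $0$. We shall see that this limit exists. If $\pi$ is $\psi$-generic, then $O_h(1)\neq0$ for some $h$, and the \emph{Bessel function}
\[ j_\pi(g)=O_h(g)/O_h(1) \]
depends neither on $h$ nor on $\vartheta$. Otherwise we put $j_\pi=0$. The \emph{Bessel coefficient} of $f\in C_c^\infty(G)$ is
\begin{equation}\label{eq:J}
J_\pi(f)=\int_G f(g)j_\pi(g)\,dg .
\end{equation}
It is to be compared with the \emph{Bessel distribution}
\[ B_\pi(f)=\ell(\pi(f)\ell^\vee), \]
where $\ell$ and $\ell^\vee$ are Whittaker functionals on $\pi$ and $\pi^\vee$, normalized by $O_h(1)=\ell(v)\ell^\vee(v^\vee)$.

Let $\mu$ be the Plancherel measure on the tempered dual $\widehat G$, and let $\check f(g)=f(g^{-1})$.

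\begin{thm}\label{thm:main}
Let $f\in C_c^\infty(G)$.
\begin{enumerate}
\item For every irreducible generic $\pi$, tempered or not,
\[ j_\pi\in L^p_\loc(G)\qquad\text{for}\quad 1\leqslant p<\frac{2M}{2M-1}. \]
In particular, the integral \eqref{eq:J} converges absolutely.
\item For every such $\pi$ we have $B_\pi(f)=J_\pi(f)$.
\item We have
\begin{equation}\label{eq:main}
W_\psi(f)=\int_{\widehat G}J_\pi(f)\,d\mu(\pi).
\end{equation}
More generally, for every relevant $g$,
\begin{equation}\label{eq:kernel}
O_{\check f}(g)=\int_{\widehat G}J_\pi(f)j_\pi(g)\,d\mu(\pi).
\end{equation}
Both integrals converge absolutely.
\end{enumerate}
\end{thm}

On the open cell, \eqref{eq:kernel} is an inversion formula for the Bessel transform.

\begin{cor}\label{cor:inv}
Let $\phi(t)=O_f(tw)$ with $f\in C_c^\infty(G)$; any $\phi\in C_c^\infty(T)$ is of this form. For $\pi\in\widehat G$ the integral
\[ \breve\phi(\pi)=\int_T\phi(t)\overline{j_\pi(tw)}\,\delta(t)^{-1}dt \]
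converges absolutely, and $\phi(t)=\int_{\widehat G}\breve\phi(\pi)j_\pi(tw)\,d\mu(\pi)$.
\end{cor}

\subsection*{Remarks}

Up to normalization, \eqref{eq:main} is the formula of Qi and Yang \cite{QY} for $\SL_2(\mathbb C)$, and that of Baruch and Mao \cite{BM2} for $\SL_2(\mathbb R)$. Their proofs start from explicit expressions for $j_\pi$ and from the Bessel inversion formulae of Bruggeman-Motohashi \cite{BrM} and Kuznetsov. Here Bessel inversion comes last.

With $B_\pi$ in place of $J_\pi$, formula \eqref{eq:main} is known for all quasi-split groups. See Sakellaridis and Venkatesh \cite[\S6.3]{SV} and Beuzart-Plessis \cite[\S2.14]{BP1}, and also Wallach \cite{Wal} and Delorme \cite{De}. The substance of Theorem \ref{thm:main} is therefore in (1) and (2), the analogue of Harish-Chandra's regularity theorem for characters.

Baruch \cite{Ba1} showed that $B_\pi$ is a function on $\Omega$. Over $p$-adic fields, regularity on all of $G$ was proved by Baruch for $\GL_2$ and $\GL_3$ (see \cite{Ba2}), and $\GL_n$ was treated by Miao \cite{Mi}. Recently Cai, Chai, Liu and Yang \cite{CCL,CCLY} proved it for all split $p$-adic groups, through germ expansions and bounds for Kloosterman sums. Over $\mathbb R$ and $\mathbb C$ it is known in rank one \cite{BM1,CQ}. To our knowledge, the Archimedean case in higher rank, the general non-split case and the exponent in (1) are new.

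For $\GL_n(\mathbb R)$, kernel formulae of the shape \eqref{eq:kernel} are the subject of Buttcane's interchange of integrals conjecture \cite{Bu}; see also Kim \cite{Ki}. That conjecture is phrased with a different, one-sided truncation, which we do not consider.

The proof has two parts. First, orbital integrals extend continuously to all functions of uniform moderate growth (Theorem \ref{thm:ext}). For $g=1$ this was known for tempered functions \cite{SV,BP2}. Over $p$-adic fields there are stability theorems of this kind by Lapid and Mao \cite{LM1,LM2}. Over $\mathbb R$ we use an algebraic finiteness lemma, modelled on the Bruhat filtration argument of Casselman, Hecht and Mili\v ci\'c \cite{CHM}.

Second, orbital integrals save a power in mean square (Lemma \ref{lem:L2}), so that no pointwise bound is needed. Square integrability without the saving is due to Beuzart-Plessis \cite[\S2.2]{BP2}, whose averaging over the torus we also use. The constant $M$ and the use of Landau's theorem in Lemma \ref{lem:Xi} come from \cite{CCLY}; we replace the Casselman-Shalika formula used there by a functional equation.

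For $\SL_2(\mathbb C)$ the range $p<2$ in (1) is optimal, by the asymptotic formula in \cite[\S4.1]{QY}. We do not claim that the range is optimal in higher rank, and we give no closed formula for $j_\pi$ there.

\subsection*{Assumption}
A complex group is regarded as a real group, which does not change $M$. We fix a maximal compact subgroup $K$ in good position, special if $F$ is $p$-adic. We embed $G$ in some $\SL_n$ and take $\|g\|\geqslant 1$ to be a bi-$K$-invariant matrix norm. Over $\mathbb R$ it is a Hilbert-Schmidt norm, so that $\|g\|^2$ is a regular function. The letter $A$ denotes a sufficiently large constant.

\section{Orbital integrals and Bessel functions}

\subsection{Functions of uniform moderate growth}
The group $G\times G$ acts on functions by $(xh)(g)=h(x^{-1}\cdot g)$. For $F=\mathbb R$, let $\fg$ be the complexified Lie algebra of $G$ and $\CU$ the enveloping algebra of $\fg\times\fg$. Let $\SA_r$ be the Fr\'echet space of smooth $h$ with
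\[ \sup_g\|g\|^{-r}|Dh(g)|<\infty\qquad\text{for all }D\in\CU. \]
For $p$-adic $F$ and an open subgroup $K_0\subset K$, let $\SA_{K_0}$ be the space of all bi-$K_0$-invariant functions, with the topology of pointwise convergence.

Let $\SA$ be the union of these spaces. A linear map on $\SA$ is called continuous if it is continuous on each of them. We have $h\vartheta_R\to h$ in $\SA_{r+1}$ for $h\in\SA_r$, and in $\SA_{K_0}$ for $h\in\SA_{K_0}$. Hence a continuous map is determined by its restriction to $C_c^\infty(G)$. The matrix coefficients of $\pi$ lie in $\SA$ and depend continuously on $v$ and $v^\vee$.

\subsection{Orbital integrals}
The orbits of the unipotent group $U$ are closed, so $O_h(g)$ converges for $h\in C_c^\infty(G)$. For $n\in U$ and a smooth $U$-invariant function $c$,
\begin{equation}\label{eq:equiv}
O_{nh}(g)=\chi(n)O_h(g),\qquad O_{ch}(g)=c(g)O_h(g).
\end{equation}

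\begin{thm}\label{thm:ext}
For every relevant $g$, the functional $h\mapsto O_h(g)$ extends continuously to $\SA$.
\end{thm}

This is proved in \S\ref{sec:stab}. The extension is given by \eqref{eq:trunc} and still satisfies the first identity in \eqref{eq:equiv}. We write $I(h)=O_h(1)$. By dominated convergence, $I(h)$ is the ordinary integral whenever $h|_N$ is integrable.

\subsection{Bessel functions}
Let $h(g)=\langle\pi(g)v,v^\vee\rangle$. By \eqref{eq:equiv}, $O_h(g)$ is a continuous $\psi$-Whittaker functional in $v$ and a continuous $\overline\psi$-Whittaker functional in $v^\vee$. Such functionals are unique up to scalars \cite{Sl}. For generic $\pi$, the form $I(h)$ is not identically zero (Lemma \ref{lem:nonzero}). Therefore, for suitable $\ell$ and $\ell^\vee$, and for all $v$ and $v^\vee$,
\begin{equation}\label{eq:mult}
I(h)=\ell(v)\ell^\vee(v^\vee),\qquad O_h(g)=I(h)j_\pi(g).
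\end{equation}
For non-generic $\pi$ the same holds with $\ell=0$. This justifies the definitions in the Introduction. In the definition of $B_\pi$, the smooth vector $\pi(f)\ell^\vee$ of $\pi$ is determined by $\langle\pi(f)\ell^\vee,v^\vee\rangle=\ell^\vee(\pi^\vee(\check f)v^\vee)$.

\section{Stability of orbital integrals}\label{sec:stab}

Both cases of Theorem \ref{thm:ext} use the following geometry. Let $V_\lambda$ be an irreducible algebraic representation of highest weight $\lambda$, of dimension greater than one. Let $v_+\in V_\lambda$ and $v_-^*\in V_\lambda^*$ be nonzero $N$-fixed vectors, and put
\[ \Delta_\lambda(g)=\langle v_-^*,gv_+\rangle. \]
This function is $U$-invariant, and extends to a linear form on $\End V_\lambda$.

Let $Y\subset\mathbb P(\End V_\lambda)$ be the $G\times G$-orbit of the projection onto the highest weight line. It is a product of flag varieties $Y_1\subset\mathbb P(V_\lambda)$ and $Y_2\subset\mathbb P(V_\lambda^*)$. It has finitely many $U$-orbits, and $\Delta_\lambda$ is nonzero exactly on the open one. Moreover:
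\begin{itemize}
\item[$(*)$] Each non-open orbit contains a point $y$ such that the unipotent radical of the stabilizer of $y$ contains a simple root subgroup of one factor of $U$.
\end{itemize}
Indeed, take for $y$ a pair of extremal weight lines. One of the two weights, say $\nu$, is not the lowest. Then $\langle\nu,\beta^\vee\rangle>0$ for some simple root $\beta$, and the root subgroup of $\beta$ has the required property.

\subsection{The Archimedean case}
Let $F=\mathbb R$. In this subsection algebraic objects are taken over $\mathbb C$. Let $\fu$ be the Lie algebra of $U$. The differential of $\chi$, still denoted by $\chi$, is nonzero on every simple root space.

Let $\CO$ be the ring of regular functions on the complexification of $G$, and $\CD=\CO\,\CU$ the ring of algebraic differential operators. Write $(\fu-\chi)\CD$ for the right ideal generated by the $X-\chi(X)$ with $X\in\fu$.

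\begin{lem}\label{lem:alg}
There is a finite-dimensional subspace $E\subset\CO$ such that
\[ \CD=(\fu-\chi)\CD+\CO^U\cdot E\cdot\CU . \]
\end{lem}

\begin{proof}
We have $\CO=\bigoplus_\lambda\CO_\lambda$, where $\CO_\lambda$ is spanned by the matrix coefficients of $V_\lambda$. Put $|\lambda|=\langle\lambda,2\rho^\vee\rangle$, where $2\rho^\vee$ is the sum of the positive coroots. The spaces $\CD_d=\sum_{|\lambda|\leqslant d}\CO_\lambda\,\CU$ form an algebra filtration of $\CD$.

Let $\CE$ be the associated graded algebra. It is generated by $\CU$ and the commutative subalgebra $\mathrm{gr}\,\CO=\bigoplus\CO_\lambda$, in which $\CO_\lambda\CO_{\lambda'}=\CO_{\lambda+\lambda'}$. We have $[X,a]=X(a)$ for $X\in\fg\times\fg$ and $a\in\mathrm{gr}\,\CO$. Consider the graded right ideal
\[ \CK=(\fu-\chi)\CE+\sum_{|\lambda|>0}\Delta_\lambda\CE . \]
It suffices to prove, for each dominant $\lambda$ with $|\lambda|>0$, that
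\begin{equation}\label{eq:goal}
\CO_{m\lambda}\subset\CK\qquad\text{for all large }m.
\end{equation}
Indeed, the monoid of dominant weights is finitely generated, so \eqref{eq:goal} gives a $d_0$ such that
\[ \CD_d\subset(\fu-\chi)\CD+\sum_{|\lambda|>0}\Delta_\lambda\CD_{d-|\lambda|}+\CD_{d-1}\qquad(d>d_0). \]
As $\CO^U$ commutes with $\fu$, induction gives $\CD=(\fu-\chi)\CD+\CO^U\CD_{d_0}$. Finally, there are only finitely many $\lambda$ with $|\lambda|\leqslant d_0$ modulo the characters of $G$, and these characters lie in $\CO^U$.

Fix $\lambda$. By the Borel-Weil theorem, the subalgebra $S=\bigoplus_m\CO_{m\lambda}$ of $\mathrm{gr}\,\CO$ is the homogeneous coordinate ring $\bigoplus_m H^0(Y,L^m)$ of $Y$, where $L$ is the hyperplane bundle. The homogeneous ideal $\fa=S\cap\CK$ contains $\Delta_\lambda$. It is $\fu$-stable, because
\begin{equation}\label{eq:comm}
X(a)=(X-\chi(X))a-a(X-\chi(X)).
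\end{equation}
Hence its radical $\fq$ is $\fu$-stable, and its zero set $Z\subset Y$ is a union of non-open $U$-orbits. We must show that $Z$ is empty.

\smallskip
\emph{Step 1. If $s\in S$ lies in $\fq\CE+(\fu-\chi)\CE$, then $s\in\fq$.}

The ideal $\fa'=\{a\in S: as^k\in\fa\text{ for some }k\}$ is $\fu$-stable by the Leibniz rule. Suppose that $\fa'\neq S$. A power of $\fq$ kills $S/\fa'$, so the annihilator of $\fq$ in $S/\fa'$ is a nonzero $\fu$-module. The action of $\fu$ is locally nilpotent, so there is $a\notin\fa'$ with $\fq a\subset\fa'$ and $\fu(a)\subset\fa'$. By \eqref{eq:comm},
\[ as\in\fa'\CE+(\fu-\chi)\CE . \]
If $D\in\CE$ has order at most $r$ in $\CU$, then $Ds^{k+r}\in s^k\CE$. Thus, for large $k$, we get $as^k\in\fa\CE+(\fu-\chi)\CE\subset\CK$. This contradicts $a\notin\fa'$. So $1\in\fa'$, that is, $s\in\fq$.

\smallskip
Let $\CN$ be the subbundle of the trivial bundle $Y\times(\fg\times\fg)$ whose fibre at $y$ is the nilradical of the stabilizer of $y$. Choose a basis $\{X_k\}$ of $\fg\times\fg$. A section of $\CN\otimes L^m$ can be written $\sigma=\sum p_kX_k$ with $p_k\in\CO_{m\lambda}$.

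\smallskip
\emph{Step 2. For every such section, $\sum p_kX_k=0$ in $\CE$.}

We have to show that the vector field $\sum p_kX_k$ lies in $\CD_{m|\lambda|-1}$. The bundle $\CN$ is the sum of two bundles coming from $Y_1$ and $Y_2$, and by symmetry we need only treat the second. By the K\"unneth formula, its sections are spanned by the left translates of those for which $X_k\in0\times\fg$ and
\[ p_k(g)=\langle(v_-^*)^m,gv_k\rangle,\qquad v_k\in V_{m\lambda}. \]
Left translation preserves the filtration, so we may assume that $\sigma$ has this form.

Evaluating $\sigma$ at the covector $v_-^*\circ g$ shows that $Q(g)=\Ad(g)\sum p_k(g)X_k$ lies in the Lie algebra of $N$. Write $Q=\sum_{\beta>0}q_\beta X_\beta$ in terms of root vectors. Our vector field is then $-\sum q_\beta\,(X_\beta,0)$.

For $b\in B$ we have $Q(bg)=(mw\lambda)(b)\Ad(b)Q(g)$. So the $q_\beta$ span a $B$-module under left translation, and $q_\beta(tg)=(mw\lambda+\beta)(t)q_\beta(g)$. If this module has a nonzero projection to $\CO_\nu$, the projection contains a nonzero left $N$-invariant function. Such a function transforms under $T$ by $w\nu$. Hence $w\nu=mw\lambda+\beta$ for some $\beta>0$, and $|\nu|<m|\lambda|$, as required.

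\smallskip
\emph{Step 3. The set $Z$ is empty.}

Otherwise, choose an orbit which is open in $Z$. By $(*)$ it contains a point $y$ for which there is $X\in\CN_y\cap\fu$ with $\chi(X)\neq0$. Let $\tilde y$ be a point above $y$ in the cone over $Y$.

Consider the coherent sheaf of sections of $\CN$ whose values along $Z$ lie in $\fu$. Near $y$ the set $Z$ is a single orbit, on which $\CN\cap\fu$ is a vector bundle. So $X$ is the value at $y$ of a local section of this sheaf. By Serre's theorem, for large $m$ there is a section $\sigma=\sum p_kX_k$ of $\CN\otimes L^m$ which takes values in $\fu$ along $Z$ and satisfies $\sigma(\tilde y)=X$.

Arrange that $X_1,\dots,X_n$ is a basis of $\fu$. Then $p_k\in\fq$ for $k>n$. Put
\[ s=\sum_{k\leqslant n}\big(\chi(X_k)p_k-X_k(p_k)\big)\in S. \]
By Step 2,
\[ s=-\sum_{k\leqslant n}(X_k-\chi(X_k))p_k-\sum_{k>n}p_kX_k . \]
So $s\in\fq$ by Step 1, and $s(\tilde y)=0$.

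On the other hand, $s(\tilde y)=\chi(X)-\mathrm{tr}\,\tau$, where $\tau\in\End\,\fu$ is given by
\[ \tau(X')=\sum_{k\leqslant n}X'(p_k)(\tilde y)\,X_k. \]
This map vanishes on the isotropy algebra $\fu_{\tilde y}$. For $X'\in\fu$ we have
\[ \Ad(e^{tX'})\,\sigma(e^{-tX'}\tilde y)\in\CN_y\cap\fu\subset\fu_{\tilde y}. \]
Differentiating at $t=0$ gives $\tau(X')\equiv[X,X']$ modulo $\fu_{\tilde y}$. Thus $\mathrm{tr}\,\tau$ is the trace of the nilpotent operator $\mathrm{ad}\,X$ on $\fu/\fu_{\tilde y}$, which is zero. Hence $s(\tilde y)=\chi(X)\neq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext} for $F=\mathbb R$]
By Lemma \ref{lem:alg}, for each $k$ we can write
\[ \|g\|^{2k}\equiv\sum_i c_ie_iD_i\pmod{(\fu-\chi)\CD}, \]
with finitely many $c_i\in\CO^U$, $e_i\in E$ and $D_i\in\CU$. Apply this operator to $\|g\|^{-2k}h$, where $h\in C_c^\infty(G)$. By \eqref{eq:equiv}, at every relevant $g$,
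\begin{equation}\label{eq:red}
O_h(g)=\sum_i c_i(g)O_{h_i}(g),\qquad h_i=e_iD_i(\|\cdot\|^{-2k}h).
\end{equation}
The space $E$ does not depend on $k$. So, given $r$ and $A$, we may choose $k$ such that each map $h\mapsto h_i$ is continuous from $\SA_r$ to $\SA_{-A}$.

The orbit of $g$ is an affine space, embedded as a closed subvariety, and its invariant measure is Lebesgue measure. Hence $\|\cdot\|^{-A}$ is integrable over it for large $A$. Therefore $h\mapsto O_h(g)$ is continuous on $C_c^\infty(G)$ for the topology of every $\SA_r$. The theorem follows.
\end{proof}

\subsection{The non-Archimedean case}
For a compact open subgroup $U_0\subset U$, put
\[ h^\#=\mathrm{vol}(U_0)^{-1}\int_{U_0}\overline{\chi(n)}\,(nh)\,dn. \]

\begin{lem}\label{lem:padic}
Let $h$ be a function on $G$, with values in any complex vector space, which is bi-invariant under an open subgroup. For all large $U_0$ and every compact $C\subset G$, the set $\mathrm{supp}\,h^\#\cap(U\cdot C)$ is relatively compact.
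\end{lem}

\begin{proof}
Let $\alpha$ be a simple relative root and $P$ the corresponding maximal parabolic subgroup, with unipotent radical $N_P$. Let $\lambda$ be the sum of the absolute roots in $N_P$, and form $V_\lambda$ and $Y$ over $F$. Let $Z\subset Y$ be the complement of the open orbit. Write $[g]$ for the image of $g$ in $\mathbb P(\End V_\lambda)$.

Take a sequence $g_i=k_ia_ik_i'$ in Cartan coordinates, with $a_i$ dominant, $k_i\to k$ and $k_i'\to k'$. Then $[g_i]$ tends to a point $y\in Y$ if and only if $|\alpha(a_i)|\to\infty$. In that case the unipotent radical of the stabilizer of $y$ is $kN_Pk^{-1}\times k'^{-1}N_P^-k'$, where $N_P^-$ is opposite to $N_P$. Also $a_i^{-1}ua_i\to1$ for $u\in N_P$, and $a_iua_i^{-1}\to1$ for $u\in N_P^-$. It follows that if $n$ lies in either factor of this radical, then $h(n^{-1}\cdot g_i)=h(g_i)$ for large $i$.

Consider the space of all functions as in the lemma, modulo those which vanish when $[g]$ is near $Z$. It is a smooth $U$-module and a module over $C^\infty(Z)$. So it is the space of sections of a $U$-equivariant $l$-sheaf on the compact space $Z$, in the sense of \cite{BZ}. We have just shown that the radical at $y$ acts trivially on the stalk at $y$. By $(*)$, each orbit in $Z$ has a point whose stalk has no $(U_y,\chi)$-coinvariants.

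Filtering by the finitely many orbits and using Frobenius reciprocity, we find that the space of sections has no $(U,\chi)$-coinvariants. Hence, for all large $U_0$, the function $h^\#$ vanishes when $[g]$ is near $Z$. Choose $U_0$ so that this holds for every $\alpha$.

Now let $g_i\to\infty$ in $U\cdot C$. The $U$-invariant regular functions, including the rational characters of $G$, are bounded on $U\cdot C$. So along a subsequence we have $|\alpha(a_i)|\to\infty$ for some $\alpha$, and $[g_i]\to y\in Y$. The norm of $g_i$ on $V_\lambda$ tends to infinity while $\Delta_\lambda(g_i)$ stays bounded. Hence $y\in Z$, and $h^\#(g_i)=0$ for large $i$ in the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext} for $p$-adic $F$]
Apply the lemma to the function $g\mapsto K_0gK_0$, with values in the vector space spanned by the double cosets. We obtain $U_0$ and a compact set $C_0$ such that $h^\#$ vanishes on $(U\cdot C)\smallsetminus C_0$ for every $h\in\SA_{K_0}$.

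Put $C_1=K_0(U_0\cdot C_0)K_0$. If $h$ vanishes on $C_1$, then $h^\#$ vanishes on $U\cdot C$. Since $O_h=O_{h^\#}$, every compactly supported $h\in\SA_{K_0}$ satisfies
\begin{equation}\label{eq:redp}
O_h(g)=O_{h\mathbf 1_{C_1}}(g)\qquad(g\in C\text{ relevant}).
\end{equation}
The right side depends on finitely many values of $h$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
We use two facts whose proofs are deferred to \S\ref{sec:completion}. The first is that
\begin{equation}\label{eq:fact1}
h\mapsto O_h\ \text{ is continuous from $\SA$ to $L^p_\loc(G)$ for }1\leqslant p<2M/(2M-1).
\end{equation}
For the second, let $I_2$ be the analogue of $I$ for the group $G\times G$ and the character $\psi\otimes\psi$. For $h\in\SA$ and $f\in C_c^\infty(G)$, put
\[ \Phi_{h,f}(x,y)=\int_Gh(xgy)f(g)\,dg. \]
The map $h\mapsto\Phi_{h,f}$ is continuous from $\SA$ to $\SA(G\times G)$, since each derivative falls on $h$ or on $f$. The second fact is the change of order of integration
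\begin{equation}\label{eq:fact2}
I_2(\Phi_{h,f})=\int_GO_h(g)f(g)\,dg .
\end{equation}

Part (1) follows at once from \eqref{eq:mult} and \eqref{eq:fact1}.

For (2), note that $I_2$ may be computed by applying $I$ in $y$ and then in $x$. Indeed, both procedures are continuous, and they agree on $C_c^\infty(G\times G)$. Let $h(g)=\langle\pi(g)v,v^\vee\rangle$ with $I(h)\neq0$. Then
\[ \Phi_{h,f}(x,y)=\langle\pi(y)v,\pi^\vee(\check f)\pi^\vee(x^{-1})v^\vee\rangle. \]
By \eqref{eq:mult}, applying $I$ in $y$ gives $\ell(v)\langle\pi(x)\pi(f)\ell^\vee,v^\vee\rangle$. Applying $I$ in $x$ then gives $I(h)B_\pi(f)$. By \eqref{eq:fact2} this equals $I(h)J_\pi(f)$, which proves (2).

For (3), we may assume that $f=f_1*f_2$ with $f_1,f_2\in C_c^\infty(G)$, by the Dixmier-Malliavin theorem \cite{DM}. For $\pi\in\widehat G$, with orthonormal basis $\{e_i\}$, put
\[ h_\pi(g)=\mathrm{tr}\big(\pi(g)\pi(f)\big)=\sum_i\big(\pi(g)\pi(f_1)e_i,\ \pi(f_2)^*e_i\big). \]
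By the Cauchy-Schwarz inequality, this sum of matrix coefficients converges in $\SA_0$, or in a fixed $\SA_{K_0}$. Each continuous seminorm of $h_\pi$ is bounded by finitely many products $\|\pi(f_1')\|_{\rm HS}\|\pi(f_2')\|_{\rm HS}$, where $f_j'$ is a derivative of $f_j$, or $f_j$ itself.

By the Plancherel theorem these products are $\mu$-integrable, and $\check f=\int h_\pi\,d\mu(\pi)$. Multiply this identity by $\vartheta_R$, take orbital integrals and let $R\to\infty$. Theorem \ref{thm:ext} and dominated convergence give
\[ O_{\check f}(g)=\int_{\widehat G}O_{h_\pi}(g)\,d\mu(\pi), \]
with absolute convergence. The functional $\ell\circ\pi(f_1)$ is bounded on the Hilbert space. So \eqref{eq:mult} gives
\[ O_{h_\pi}(g)=j_\pi(g)\sum_i\ell(\pi(f_1)e_i)\,(\pi(f_2)\ell^\vee,e_i)=j_\pi(g)B_\pi(f). \]
Together with (2), this proves \eqref{eq:kernel}. The case $g=1$ is \eqref{eq:main}. \qed

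\begin{proof}[Proof of Corollary \ref{cor:inv}]
Put $h^*(g)=\overline{h(g^{-1})}$. Then $O_{h^*}(g)=\overline{O_h(g^{-1})}$ for $g\in\Omega\cup\{1\}$. If $\pi$ is unitary, $h\mapsto h^*$ preserves its matrix coefficients, so $j_\pi(g^{-1})=\overline{j_\pi(g)}$ on $\Omega$. By Theorem \ref{thm:main}(1) and Fubini's theorem,
\[ J_\pi(\check f)=\int_Gf\,\overline{j_\pi}\,dg=\breve\phi(\pi), \]
with absolute convergence. Now apply \eqref{eq:kernel} to $\check f$.
\end{proof}

\section{Estimates for orbital integrals}

\subsection{Preliminaries}
Define $\Delta(utwv)=\delta(t)^{-1/2}$ on $\Omega$. This is a power of $|\Delta_{2\rho}|$, where $2\rho$ is the sum of the positive roots, so it is locally bounded on $G$. We have $dg=\Delta^2\,du\,dt\,dv$.

Let $\varphi_s(bk)=\delta(b)^{s/2}$ for $b\in B$ and $k\in K$. Let $\Xi(g)=\int_K\varphi_1(kg)\,dk$ be Harish-Chandra's function. We use the following standard facts (see \cite[Ch.~4]{Wal}, \cite[\S\S II, IV]{Wald} and \cite[Ch.~3]{Sh}).

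\begin{itemize}
\item[(a)] We have $\int_K\Xi(xky)\,dk=\Xi(x)\Xi(y)$, $\|g\|^{-A}\ll\Xi(g)\leqslant1$ and $\Xi(xy)\ll\Xi(x)\|y\|^A$. For $u\in N$ and $\varepsilon>0$, we have $\varphi_1(wu)\ll1$ and $\Xi(u)\ll\varphi_{1-\varepsilon}(wu)$.
\item[(b)] The integral $c(s)=\int_N\varphi_s(wu)\,du$ converges for $\Re s>1$ and continues meromorphically.
\item[(c)] For a generic character $\xi$ of $N$, the Jacquet integral
\[ W_s^\xi(g)=\int_N\varphi_s(wug)\overline{\xi(u)}\,du \]
continues to an entire function of $s$, locally uniformly in $g$. It satisfies $W_s^\xi=\gamma_\xi(s)W_{2-s}^\xi$ with $\gamma_\xi$ meromorphic.
\end{itemize}

Let $N'=[N,N]$. Then $N/N'=\prod_\alpha F_\alpha$, where $\alpha$ runs over the Galois orbits of simple roots and $F_\alpha$ is the field of definition of $\alpha$. An element $t\in T$ acts on $F_\alpha$ by $\alpha(t)$, and
\begin{equation}\label{eq:delta}
\delta(t)=\prod_\alpha|\alpha(t)|_{F_\alpha}^{a_\alpha}.
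\end{equation}
The generic characters form finitely many $T$-orbits, and the orbit maps are submersions.

Put $\omega(g)=\|g\|^{-A}$.

\begin{lem}\label{lem:easy}
For $\theta<1$, the function $\omega\Delta^{-\theta}$ is integrable on $G$ if $A$ is large. Moreover,
\[ \int_G\omega(xgy)\omega(g)\,dg\ll\Xi(x)\Xi(y). \]
\end{lem}

\begin{proof}
The function $\Delta^{-\theta}\varphi_{2-\theta}$ transforms by $\delta$ under $B$. So its integral over $K$ is a constant multiple of its integral over $wN$, which is $c(2-\theta)<\infty$. The Iwasawa decomposition now gives the first claim. For the second, bound $\omega(xgy)$ by $\Xi(xgy)$, average $g$ over $K\times K$, and use (a).
\end{proof}

\begin{lem}\label{lem:Xi}
For $0\leqslant\eta<1/M$ we have $\int_{N'}\Xi(u)^{1-\eta}du<\infty$. Consequently $\int_N\Xi\,|\kappa|\,du<\infty$ for every Schwartz-Bruhat function $\kappa$ on $N/N'$.
\end{lem}

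\begin{proof}
Choose $\kappa_0\geqslant0$ on $N/N'$, positive at the identity, of the form $\kappa_0(u)=\int\widehat\kappa_0(\xi)\overline{\xi(u)}\,d\xi$ with $\widehat\kappa_0\in C_c^\infty$. By (a), both claims follow if
\[ \zeta(s)=\int_N\varphi_s(wu)\kappa_0(u)\,du \]
converges for real $s>1-1/M$. This is the Laplace transform of a positive measure supported on a half-line. By Landau's theorem, it is enough to continue $\zeta$ holomorphically to $\Re s>1-1/M$.

For $\Re s>1$ we have $\zeta(s)=\int W_s^\xi(1)\widehat\kappa_0(\xi)\,d\xi$. Restrict this integral to an increasing sequence of compact sets exhausting the generic characters. We obtain entire functions $\zeta_n$ which tend to $\zeta$ on $\Re s>1$ and satisfy $\zeta_n(s)\ll c(\Re s)$ there.

Let $\xi_j$ represent the orbits of generic characters, and let $\xi(u)=\xi_j(tut^{-1})$. A change of variables gives $W_s^{\xi_j}(t)=\delta(t)^{1-s/2}W_s^\xi(1)$. So, by (c),
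\[ W_s^\xi(1)=\gamma_{\xi_j}(s)\,\delta(t)^{s-1}\,W_{2-s}^\xi(1). \]
By \eqref{eq:delta}, $\delta(t)\asymp\prod|\xi_\alpha|_{F_\alpha}^{a_\alpha}$, where the $\xi_\alpha\in F_\alpha$ are the coordinates of $\xi$. Hence $\delta(t)^{\Re s-1}$ is locally integrable in $\xi$ when $\Re s>1-1/M$. Thus
\[ \zeta_n(s)\ll c(2-\Re s)\sum_j|\gamma_{\xi_j}(s)|\qquad(1-1/M<\Re s<1), \]
uniformly in $n$. The implied constant is uniform when $\Re s$ stays away from $1-1/M$.

As $c$ and the $\gamma_{\xi_j}$ are meromorphic, the subharmonic functions $\log|\zeta_n|$ have a common locally integrable majorant on the half-plane $\Re s>1-1/M$. By the mean value inequality, the $\zeta_n$ are locally uniformly bounded there. Vitali's theorem gives the continuation.
\end{proof}

\subsection{A mean square bound}
For $F=\mathbb R$, let $\nu(h)=\sum_D\sup_g\|g\|^A|Dh(g)|$, where $D$ runs over a basis of the elements of $\CU$ of order at most $2\dim T$. For $p$-adic $F$, let $\nu(h)=\sup_g\|g\|^A|h(g)|$.

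\begin{lem}\label{lem:L2}
Let $0<\epsilon<1/M$. For $h\in C_c^\infty(G)$,
\[ \int_T|O_h(tw)|^2\Delta(tw)^{2-\epsilon}\,dt\ll\nu(h)^2 . \]
For $p$-adic $F$, the implied constant depends on a subgroup $K_0$ with $h\in\SA_{K_0}$.
\end{lem}

\begin{proof}
We first average over the character. For a unitary character $\xi$ of $U$, define $O_h^\xi$ on $\Omega$ with $\xi$ in place of $\chi$. The Plancherel formula on $(N/N')^2$ gives
\begin{equation}\label{eq:avg}
\int\!\!\int_T|O_h^\xi(tw)|^2\Delta^{2-\epsilon}\,dt\,d\xi\ll\int_{N'\times N'}\int_G|h(ugv)h(g)|\,\Delta(g)^{-\epsilon}\,dg\,du\,dv.
\end{equation}
Suppose that $|h|\leqslant\omega$, and choose $\epsilon<\eta<1/M$. Apply H\"older's inequality for the measure $\omega(g)dg$, noting that $\omega\leqslant1$. By Lemma \ref{lem:easy}, the inner integral on the right is at most
\[ \Big(\int_G\omega(ugv)\omega(g)\,dg\Big)^{1-\eta}\Big(\int_G\omega\Delta^{-\epsilon/\eta}\,dg\Big)^{\eta}\ll\big(\Xi(u)\Xi(v)\big)^{1-\eta}. \]
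By Lemma \ref{lem:Xi} and homogeneity, \eqref{eq:avg} is $O(\sup_g\|g\|^{2A}|h(g)|^2)$ for every $h$.

To remove the average, let $z=(z_1,z_2)\in T\times T$. Put $h^z(g)=h(z\cdot g)$, $\chi^z(n)=\chi(z^{-1}nz)$ and $\delta(z)=\delta(z_1z_2)$. Then
\[ O_{h^z}(g)=\delta(z)^{-1}O_h^{\chi^z}(z\cdot g)\qquad(g\in\Omega). \]
Let $T_0$ be a small compact neighbourhood of $1$ in $T\times T$. Sobolev's inequality in the variable $z$ gives
\[ |O_h(tw)|^2\ll\sum_D\int_{T_0}|O_{(Dh)^z}(tw)|^2dz, \]
where $D$ runs over finitely many operators of order at most $2\dim T$ coming from $T\times T$. For $p$-adic $F$ this holds with $D=1$, because $h^z=h$ for $z$ near $1$.

Multiply by $\Delta^{2-\epsilon}$ and integrate over $t$. The map $z\mapsto\chi^z$ is a submersion, so it pushes the measure $dz$ on $T_0$ forward to a measure with bounded density. The result is therefore bounded by the left side of \eqref{eq:avg} for the functions $Dh$.
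\end{proof}

\section{Completion of the proof of Theorem \ref{thm:main}}\label{sec:completion}

It remains to prove \eqref{eq:fact1} and \eqref{eq:fact2}.

\subsection{Local integrability}
For a compact set $C\subset G$, let
\[ V_C(t)=\mathrm{vol}\{(u,v)\in N\times N:utwv\in C\}. \]
Let $T_1$ be a compact neighbourhood of $1$ in $T$. Then $V_C(t)\ll V_{T_1C}(t_1t)$ for $t_1\in T_1$. So for any $\epsilon'>0$, Lemma \ref{lem:easy} gives
\[ V_C(t)\Delta(tw)^{1+\epsilon'}\ll\int_TV_{T_1C}(t')\Delta(t'w)^{1+\epsilon'}dt'=\int_{T_1C}\Delta^{-1+\epsilon'}dg<\infty. \]

Let $1\leqslant p<2M/(2M-1)$. Since $(2-p)/p>1-1/M$, we can choose $0<\epsilon<1/M$ and $\beta$ with $1-\epsilon<\beta<(2-p)/p$. Take $\epsilon'=\beta-1+\epsilon$. For $h\in C_c^\infty(G)$, Lemma \ref{lem:L2} gives
\[ \int_C|O_h|^2\Delta^\beta dg=\int_T|O_h(tw)|^2\Delta^{\beta+2}V_C(t)\,dt\ll\int_T|O_h(tw)|^2\Delta^{2-\epsilon}dt\ll\nu(h)^2. \]
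As $\beta p/(2-p)<1$, H\"older's inequality and Lemma \ref{lem:easy} yield
\[ \int_C|O_h|^pdg\leqslant\Big(\int_C|O_h|^2\Delta^\beta dg\Big)^{p/2}\Big(\int_C\Delta^{-\beta p/(2-p)}dg\Big)^{1-p/2}\ll\nu(h)^p. \]

Combine this with \eqref{eq:red} or \eqref{eq:redp}. We see that $h\mapsto O_h\in L^p(C)$ is continuous on compactly supported functions for the topology of each $\SA_r$ or $\SA_{K_0}$. Hence, for $h\in\SA$, the limit \eqref{eq:trunc} also holds in $L^p(C)$, and it depends continuously on $h$. This proves \eqref{eq:fact1}.

\subsection{Change of order of integration}
Both sides of \eqref{eq:fact2} are now continuous in $h$, so we may assume that $h\in C_c^\infty(G)$. If $f$ is supported in $\Omega$, then $\Phi_{h,f}$ has compact support on $U$, and \eqref{eq:fact2} is Fubini's theorem. We have to exclude a contribution from $G\smallsetminus\Omega$.

For $\Phi\in\SA(G\times G)$ and $z\in T\times T$, put $\Phi^z(x)=\Phi(zxz^{-1})$. Note that $(\Phi_{h,f})^z=\Phi_{h^z,f^z}$. For $\kappa\in C_c^\infty(T\times T)$, the function
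\[ \widehat\kappa(n)=\int\kappa(z)\delta(z)^{-1}\,\overline{(\psi\otimes\psi)(z^{-1}nz)}\,dz \]
is a Schwartz-Bruhat function on $(N/N')^2$, because the orbit map is a submersion. The identity
\begin{equation}\label{eq:torus}
\int\kappa(z)I_2(\Phi^z)\,dz=\int_U\Phi(n)\widehat\kappa(n)\,dn
\end{equation}
is clear for compactly supported $\Phi$. By truncation, it holds whenever the right side converges absolutely.

Choose $f_k\in C_c^\infty(\Omega)$ with $|f_k|\leqslant|f|$ and $f_k\to f$ pointwise on $\Omega$. By \eqref{eq:torus} and the case already treated,
\[ \int\kappa(z)\int_GO_{h^z}f_k^z\,dg\,dz=\int_U\Phi_{h,f_k}\widehat\kappa\,dn. \]
We let $k\to\infty$ and use dominated convergence on both sides. On the left this is justified by \eqref{eq:fact1}. On the right, $\Phi_{|h|,|f|}(x,y)\ll\Xi(x)\Xi(y)$ by Lemma \ref{lem:easy}, and Lemma \ref{lem:Xi} applies. Using \eqref{eq:torus} once more, we get
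\[ \int\kappa(z)\int_GO_{h^z}f^z\,dg\,dz=\int\kappa(z)I_2(\Phi_{h^z,f^z})\,dz . \]
The factors multiplying $\kappa(z)$ on the two sides are continuous in $z$, and $\kappa$ is arbitrary. So they agree at $z=1$, which is \eqref{eq:fact2}. The proof of Theorem \ref{thm:main} is complete.

\appendix
\section{Whittaker integrals of matrix coefficients}

The following lemma was used in \eqref{eq:mult}. Its proof depends only on Theorem \ref{thm:ext} and Lemma \ref{lem:padic}.

\begin{lem}\label{lem:nonzero}
If $\pi$ is irreducible and $\psi$-generic, then $I(h)\neq0$ for some matrix coefficient $h$ of $\pi$.
\end{lem}

\begin{proof}
Let $F$ be $p$-adic. By Lemma \ref{lem:padic} with $C=\{1\}$, the function $h^\#$ has compact support on $N$. Hence
\[ I(h)=I(h^\#)=\int_{N_1}h\overline\psi\,du \]
for all large compact open subgroups $N_1\subset N$. This is the stable integral of Lapid and Mao. They prove that it is not identically zero on the matrix coefficients of an irreducible generic representation \cite[\S2]{LM2}.

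Let $F=\mathbb R$. By the theorems of Casselman and Wallach \cite{Wal}, $\pi$ is a closed subrepresentation of a principal series $\Pi$. We use two results of \cite{CHM}. The space of continuous Whittaker functionals on a principal series is one-dimensional, and the functor of continuous Whittaker functionals is exact on Casselman-Wallach representations. Thus a nonzero Whittaker functional $\ell_\Pi$ on $\Pi$ is nonzero on $\pi$.

Let $v\in\Pi$ and $v^\vee\in\Pi^\vee$ be supported in $\Omega$, compactly modulo $B$. Their matrix coefficient $h$ satisfies
\[ h(u)=\int_Nv(wnu)v^\vee(wn)\,dn\qquad(u\in N), \]
which has compact support on $N$. So
\[ I(h)=\int_Nv(wu)\overline{\psi(u)}\,du\int_Nv^\vee(wn)\psi(n)\,dn, \]
and this is nonzero for suitable $v$ and $v^\vee$.

Fix such a $v^\vee$ and let $v$ vary over $\Pi$. Then $I(h)$ is a nonzero continuous Whittaker functional in $v$, hence a nonzero multiple of $\ell_\Pi$. It is therefore nonzero for some $v\in\pi$. For this $v$, the function $h$ is a matrix coefficient of $\pi$.
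\end{proof}

\begin{thebibliography}{CCLY}

\bibitem[Ba1]{Ba1} E.~M. Baruch. On Bessel distributions for quasi-split groups. \emph{Trans. Amer. Math. Soc.}, 353:2601--2614, 2001.

\bibitem[Ba2]{Ba2} E.~M. Baruch. Bessel distributions for $\GL(3)$ over the $p$-adics. \emph{Pacific J. Math.}, 217:11--27, 2004.

\bibitem[BM1]{BM1} E.~M. Baruch and Z.~Mao. Bessel identities in the Waldspurger correspondence over the real numbers. \emph{Israel J. Math.}, 145:1--81, 2005.

\bibitem[BM2]{BM2} E.~M. Baruch and Z.~Mao. A Whittaker-Plancherel inversion formula for $\SL(2,\mathbb R)$. \emph{J. Funct. Anal.}, 238:221--244, 2006.

\bibitem[BP1]{BP1} R.~Beuzart-Plessis. Plancherel formula for $\GL_n(F)\backslash\GL_n(E)$ and applications to the Ichino-Ikeda and formal degree conjectures for unitary groups. arXiv:1812.00047.

\bibitem[BP2]{BP2} R.~Beuzart-Plessis. Multiplicities and Plancherel formula for the space of nondegenerate Hermitian matrices. arXiv:2008.05036.

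\bibitem[BrM]{BrM} R.~W. Bruggeman and Y.~Motohashi. Sum formula for Kloosterman sums and fourth moment of the Dedekind zeta-function over the Gaussian number field. \emph{Funct. Approx. Comment. Math.}, 31:23--92, 2003.

\bibitem[Bu]{Bu} J.~Buttcane. Bessel functions on $\GL(n)$, I. arXiv:2301.06934.

\bibitem[BZ]{BZ} I.~N. Bernstein and A.~V. Zelevinsky. Representations of the group $\GL(n,F)$ where $F$ is a non-Archimedean local field. \emph{Russian Math. Surveys}, 31(3):1--68, 1976.

\bibitem[CCL]{CCL} L.~Cai, J.~Chai and Y.~Liu. Bessel distributions and Kloosterman sums. arXiv:2606.29852.

\bibitem[CCLY]{CCLY} L.~Cai, J.~Chai, Y.~Liu and M.~Yang. Kloosterman sums and Pl\"ucker height zeta functions. arXiv:2610.41332.

\bibitem[CHM]{CHM} W.~Casselman, H.~Hecht and D.~Mili\v ci\'c. Bruhat filtrations and Whittaker vectors for real groups. \emph{Proc. Sympos. Pure Math.}, 68:151--190, 2000.

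\bibitem[CQ]{CQ} J.~Chai and Z.~Qi. Bessel identities in the Waldspurger correspondence over the complex numbers. arXiv:1802.01229.

\bibitem[De]{De} P.~Delorme. Formule de Plancherel pour les fonctions de Whittaker sur un groupe r\'eductif $p$-adique. \emph{Ann. Inst. Fourier}, 63:155--217, 2013.

\bibitem[DM]{DM} J.~Dixmier and P.~Malliavin. Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables. \emph{Bull. Sci. Math.}, 102, 1978.

\bibitem[Ki]{Ki} D.~Kim. Integral representations for Bessel functions on $\GL(n,\mathbb R)$. arXiv:2612.04101.

\bibitem[LM1]{LM1} E.~Lapid and Z.~Mao. Stability of certain oscillatory integrals. \emph{Int. Math. Res. Not.}, 2013.

\bibitem[LM2]{LM2} E.~Lapid and Z.~Mao. A conjecture on Whittaker-Fourier coefficients of cusp forms. \emph{J. Number Theory}, 146:448--505, 2015.

\bibitem[Mi]{Mi} X.~Miao. Bessel functions and Kloosterman integrals on $\GL(n)$. arXiv:2208.01016.

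\bibitem[QY]{QY} Z.~Qi and C.~Yang. A Whittaker-Plancherel inversion formula for $\SL_2(\mathbb C)$. arXiv:1808.03882.

\bibitem[Sh]{Sh} F.~Shahidi. \emph{Eisenstein Series and Automorphic $L$-Functions}. Amer. Math. Soc., 2010.

\bibitem[Sl]{Sl} J.~A. Shalika. The multiplicity one theorem for $\GL_n$. \emph{Ann. of Math.}, 100:171--193, 1974.

\bibitem[SV]{SV} Y.~Sakellaridis and A.~Venkatesh. Periods and harmonic analysis on spherical varieties. \emph{Ast\'erisque}, 396, 2017.

\bibitem[Wald]{Wald} J.-L. Waldspurger. La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra). \emph{J. Inst. Math. Jussieu}, 2:235--333, 2003.

\bibitem[Wal]{Wal} N.~R. Wallach. \emph{Real Reductive Groups I, II}. Academic Press, 1988 and 1992.

\end{thebibliography}

\end{document}
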